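\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\br}{\mathbf r}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\hD}{\widehat D}
\renewcommand{\Re}{\operatorname{Re}}
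\DeclareMathOperator{\Sym}{Sym}

\title{Complete asymptotic expansions for the superdiffusive\\ Stochastic Burgers Equation at the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Stochastic Burgers Equation with a fixed microscopic regularisation and a coupling constant $\lambda$ of order one. Cannizzaro, Moulard and Toninelli proved that its diffusion coefficient equals $C_\eff(\lambda)(\log t)^{2/3}$ up to an error $O((\log t)^{1/2+o(1)})$, and that its large-scale limit is Gaussian. We extend both results to all orders. The diffusion coefficient has a complete asymptotic expansion, which begins with
\[
D_{1,1}(t)=C_\eff(\lambda)\Big(\log\tfrac t{t_0}+\big(\tfrac13+\log\tfrac43\big)\log\log\tfrac t{t_0}+o(1)\Big)^{2/3},
\]
and in which, apart from the prefactor, the model enters only through the time scale $t_0$. The rescaled semigroup has an Edgeworth-type expansion with universal coefficients, and the exact rate in the superdiffusive central limit theorem is $(\log\tau)^{-1/2}$. The proof rests on two non-perturbative resolvent estimates, which reduce the dynamics at each large scale to a closed system whose only parameter is the running coupling constant.
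\end{abstract}

\tableofcontents

\section{Introduction}

At its critical dimension, a non-linear stochastic PDE may approach a Gaussian limit only logarithmically fast. Renormalization Group (RG) heuristics describe this approach in great detail. They predict that the effective strength of the non-linearity obeys an autonomous flow equation, that large-scale observables have expansions in this running coupling, and that the microscopic model survives only through one constant of integration. In this work we establish this picture, to all orders and at strong coupling, for the diffusion coefficient and the semigroup of the two-dimensional Stochastic Burgers Equation (SBE).

The SBE was proposed by van Beijeren, Kutner and Spohn~\cite{vBKS} to describe driven diffusive systems with one conservation law. We consider the regularised version of~\cite{CMT}, with the drive along the first axis:
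\begin{equation}\label{e:SBE}
\partial_t u=\tfrac12\Delta u+\lambda\,\partial_1\,\rho^{*2}*u^2+\nabla\cdot(\rho*\vec\xi\,)\qquad\text{on }\R_+\times\R^2 .
\end{equation}
Here $\lambda>0$, $\vec\xi$ is an $\R^2$-valued space-time white noise, and $\rho$ is a smooth even probability density supported in the unit ball. We take $u(0)=\rho*\eta$, for $\eta$ a spatial white noise with law $\mathbb P$, so that $u$ is stationary. The diffusion matrix is
\[
D_{i,j}(t)=\frac1t\int_{\R^2}x_ix_j\,[S(t,x)-S(0,x)]\,\dd x,\qquad S(t,x)=\mathbf E[u(0,0)u(t,x)].
\]
Only $D_{1,1}$ is non-trivial, as $D_{2,2}=1$ and $D_{1,2}=0$. Cannizzaro, Moulard and Toninelli~\cite{CMT} confirmed the $(\log t)^{2/3}$ law predicted in~\cite{vBKS} by proving that
\begin{equation}\label{e:CMT}
D_{1,1}(t)=C_\eff(\log t)^{2/3}+O\big((\log t)^{1/2+o(1)}\big),\qquad C_\eff=C_\eff(\lambda)=\Big(\frac{3\lambda^2}{2\pi}\Big)^{2/3}.
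\end{equation}
They also showed that, after superdiffusive rescaling, the semigroup of $u$ converges to that of a linear Stochastic Heat Equation (SHE).

\subsection{The main results: diffusivity and large-scale limit to all orders}

We call an object \emph{universal} if it depends neither on $\lambda$ nor on $\rho$. Our first result replaces the error term in~\eqref{e:CMT} by a complete expansion.

\begin{theorem}\label{th:D}
Let $c_\star=\frac13+\log\frac43$. There are universal polynomials $\mathcal P_k$, $k\ge1$, with $\deg\mathcal P_k\le k$, such that the following holds. For all $\lambda$ and $\rho$ there is $t_0=t_0(\lambda,\rho)>0$ for which, with $L=\log(t/t_0)$ and for every $K\ge0$,
\begin{equation}\label{e:main}
\Big(\frac{D_{1,1}(t)}{C_\eff}\Big)^{3/2}=L+c_\star\log L+\sum_{k=1}^K\frac{\mathcal P_k(\log L)}{L^k}+O\Big(\Big(\frac{\log L}{L}\Big)^{K+1}\Big)\qquad\text{as }t\to\infty .
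\end{equation}
\end{theorem}

In particular, the error in~\eqref{e:CMT} is eventually positive and tends to zero:
\[
D_{1,1}(t)=C_\eff(\log t)^{2/3}+\frac{2C_\eff}{3}\,\frac{c_\star\log\log t-\log t_0+o(1)}{(\log t)^{1/3}} .
\]

\begin{remark}
The constant $t_0$ cannot be universal. By diffusive scaling, replacing $\rho$ with $s^{-2}\rho(\cdot/s)$ changes $D(t)$ into $D(t/s^2)$, and so multiplies $t_0$ by $s^2$.
\end{remark}

The expansion is obtained by integrating a flow equation (Proposition~\ref{p:flow}). It is formulated in terms of the Laplace average of the diffusivity and of the \emph{running coupling},
\begin{equation}\label{e:g}
\hD(z)=z^2\int_0^\infty e^{-zt}\,tD_{1,1}(t)\,\dd t,\qquad g(\mu)=\frac{\lambda^2}{\pi\hD(\mu)^{3/2}}\sim\frac{2}{3\log(1/\mu)}\quad(\mu\downarrow0).
\end{equation}

We turn to the central limit theorem. For large $\tau$, set $d=\hD(1/\tau)$ and
\begin{equation}\label{e:scaling}
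u^\tau(t,x)=\tau^{1/2}d^{1/4}\,u\big(\tau t,\sqrt{\tau d}\,x_1,\sqrt\tau\,x_2\big).
\end{equation}
At time zero, $u^\tau$ is a mollification of a white noise, and it determines that white noise. As in~\cite{CMT}, we may therefore regard its semigroup $P^\tau_t$ as acting on $L^2(\mathbb P)$. For $\Lambda\geq1$, let $\cV_\Lambda$ be the space of centred functionals in the Wiener chaoses of order at most $\Lambda$ whose kernels have Fourier support in $\{\frac12\sum_i|p_i|^2\le\Lambda\}$. The union of these spaces and the constants span a dense subspace of $L^2(\mathbb P)$.

The operators $E$ and $\sA$ in the next statement are defined at the end of this introduction. The first is minus the generator of the SHE with identity diffusion matrix, and $\sA-\sA^*$ is the formal generator of the flow $\partial_tu=\sqrt\pi\,\partial_1u^2$.

\begin{theorem}\label{th:CLT}
There are universal linear maps $Q_k(t)\colon\bigcup_\Lambda\cV_\Lambda\to L^2(\mathbb P)$, $k\ge0$, such that for all $K,\Lambda,T$, all large $\tau$ and all $F\in\cV_\Lambda$,
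\[
\sup_{t\le T}\Big\|P^\tau_tF-\sum_{k=0}^Kg(1/\tau)^{k/2}\,Q_k(t)F\Big\|\le C\,(\log\tau)^{-(K+1)/2}\,\|F\|,
\]
with $C=C(K,\Lambda,T,\lambda,\rho)$. The first two are
\[
Q_0(t)=e^{-tE},\qquad Q_1(t)=\int_0^te^{-(t-s)E}(\sA-\sA^*)e^{-sE}\,\dd s .
\]
\end{theorem}

Let $\widetilde P^\tau_t$ be the semigroup in the normalisation of~\cite{CMT}, that is, with $(\log\tau)^{2/3}$ in place of $d$ in~\eqref{e:scaling}. Let $P^\eff_t$ be the semigroup of the SHE with diffusion matrix $\mathrm{diag}(C_\eff,1)$. The convergence $\widetilde P^\tau_t\to P^\eff_t$ of~\cite[Theorem 1.4]{CMT} then has the following exact rate.

\begin{corollary}\label{c:rate}
For every non-zero $F\in\cV_\Lambda$ and every $t>0$, in $L^2(\mathbb P)$,
\[
\lim_{\tau\to\infty}\sqrt{\log\tau}\,\big(\widetilde P^\tau_tF-P^\eff_tF\big)=\frac{\lambda}{\sqrt\pi}\int_0^tP^\eff_{t-s}(\sA-\sA^*)P^\eff_sF\,\dd s\neq0 .
\]
If moreover the Fourier kernels of $F$ vanish near the origin, then $\sup_{t\ge0}\|\widetilde P^\tau_tF-P^\eff_tF\|\asymp(\log\tau)^{-1/2}$.
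\end{corollary}

\subsection{Relation with the literature and future perspectives}

The rigorous study of superdiffusion in this class of models began with the two-dimensional Asymmetric Simple Exclusion Process (ASEP). Landim, Quastel, Salmhofer and Yau~\cite{LQSY} proved that its diffusivity diverges, and Yau~\cite{Yau} obtained the exponent $2/3$ in the Laplace sense, up to diverging corrections. De Gaspari and Haunschmid-Sibitz~\cite{DGHS} proved a result of the same type for the SBE, whose weak coupling limit was identified in~\cite{CGT}.

The closest work to ours is~\cite{CMT}, and we use the leading term of~\eqref{e:CMT} as an input. The central limit theorem of~\cite{CMT} has since been extended to general non-linearities by Cannizzaro, Klose and Moulard~\cite{CKM}. Moulard~\cite{Mou} proved an invariance principle for ASEP and found the leading term of its diffusivity. In both~\cite{CMT} and~\cite{Mou} the relative error on the diffusivity is $(\log t)^{-1/6+o(1)}$, and the resolvent estimate in~\cite[Theorem 4.1]{CMT} has the same rate. We know of no earlier rigorous identification of a subleading term for these models.

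On the physics side, the field-theoretic RG for driven diffusive systems is due to Janssen and Schmittmann~\cite{JS}, and the form of~\eqref{e:main} is what such a flow predicts. We have not found the value of $c_\star$ in the literature, but claim no priority for the formal two-loop computation behind it.

Several ingredients of the proof have earlier sources. The continued fraction in the chaos index comes from~\cite{LQSY,Yau}. The weights in that index belong to the theory of the graded sector condition~\cite{KLO}. The test function in our Cluster Lemma is modelled on the fluctuation-dissipation equation of Landim and Yau~\cite{LY}, and the Decoupling Lemma uses a conjugation in the manner of Combes and Thomas~\cite{CT}. Scale-by-scale recursions for an effective diffusivity were developed for diffusions in a critical random drift in~\cite{CMOW,ABK}. In particular, the idea of perturbing around the exact, unknown diffusivity at a nearby scale is central in~\cite{ABK}.

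We expect~\eqref{e:main} to hold with the same $c_\star$ and $\mathcal P_k$ for the models of~\cite{CKM,Mou}, but we do not prove this. We also do not determine $t_0$, and make no claim that the series converge.

\subsection*{Organization of the paper}

Section~\ref{s:prel} recalls what we need from~\cite{CMT}, sets up the resolvent and explains the strategy. The non-perturbative estimates are proved in Section~\ref{s:est} and are combined in Section~\ref{s:exp} into an expansion of the resolvent. Theorem~\ref{th:CLT} and Corollary~\ref{c:rate} are proved in Section~\ref{s:CLT}, and Theorem~\ref{th:D} in Section~\ref{s:D}. The value of $c_\star$ is computed in Appendix~\ref{a:two}.

\subsection*{Notations and Fock spaces}

For $p\in\R^2$, we write $\bar p$ for its first coordinate and $\omega(p)=\frac12|p|^2$. Let $\Gamma_n$ be the space of symmetric complex functions of $n$ momenta $p_1,\dots,p_n\in\R^2$, with the plain $L^2$ norm. The chaos expansion identifies the centred elements of $L^2(\mathbb P)$ with $\Gamma=\bigoplus_{n\ge1}\Gamma_n$. Our kernels are the Fourier transforms of those in~\cite{CMT}, times $\sqrt{n!}$. We denote by $\Pi_n$ the projection on $\Gamma_n$, by $\cN$ the number operator, and by $\sa_q,\sa_q^*$ the annihilation and creation operators. We use the multipliers
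\[
X=\tfrac12\sum_i\bar p_i^{\,2},\qquad E=\sum_i\omega(p_i),\qquad Y=E-X ,
\]
and call $E$ the energy. For $x>0$ and $s\in\R$, set
\[
\|\psi\|_{s,x}=\|(x+E)^{s/2}\psi\|,\qquad \|\psi\|_s=\|\psi\|_{s,1},\qquad \ell_x=\log(e+1/x).
\]
The space $\cK_s$ consists of the $\psi$ with $\|\cN^k\psi\|_s<\infty$ for all $k$. For a sesquilinear form $B$, we let $[B]$ be the best constant in $|\langle\phi,B\psi\rangle|\le[B]\,\|X^{1/2}\phi\|\,\|X^{1/2}\psi\|$.

Given a bounded symmetric function $V(q,q')$, define
\[
\sA[V]=-\frac{\ii}{2\sqrt\pi}\iint(\bar q+\bar q')V(q,q')\,\sa_q^*\sa_{q'}^*\sa_{q+q'}\,\dd q\,\dd q',\qquad \sA=\sA[1].
\]
Explicitly, for $\psi\in\Gamma_n$,
\begin{equation}\label{e:A}
(\sA[V]\psi)(p_1,\dots,p_{n+1})=\frac{-\ii}{\sqrt{\pi(n+1)}}\sum_{k<l}(\bar p_k+\bar p_l)V(p_k,p_l)\,\psi\big(p_k+p_l,(p_i)_{i\neq k,l}\big).
\end{equation}
Constants $C$, and those implicit in $\lesssim$, may depend on $\lambda$ and $\rho$.

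\section{Preliminaries, novelties and roadmap}\label{s:prel}

\subsection{The generator of SBE}

Let $\theta(p)=\int\rho(y)e^{-\ii p\cdot y}\dd y$, $V_\rho(q,q')=\theta(q)\theta(q')\theta(q+q')$ and $A=\lambda\pi^{-1/2}\sA[V_\rho]$. We use the following results of~\cite{CMT}, and no others.
\begin{itemize}
\item[(F1)] (\cite[Section 2.1]{CMT}) Equation~\eqref{e:SBE} defines a stationary Markov process, and $S(t,\cdot)$ decays faster than any power.
\item[(F2)] (\cite[Sections 1.3 and 2.2]{CMT}) Under the identification of functionals of $\rho*\eta$ with functionals of $\eta$, its semigroup $P_t$ is a strongly continuous contraction semigroup on $\Gamma$. The space $\cK_2$ is a core for the generator $\cL$, and $\cL=-E+A-A^*$ on $\cK_2$.
\item[(F3)] (\cite[Theorem 1.1]{CMT}) $D_{1,1}(t)\sim C_\eff(\log t)^{2/3}$ as $t\to\infty$.
\end{itemize}
All the operators below commute with the total momentum $p_1+\dots+p_n$, except where position variables are explicitly used. Our bounds on $A$ start from the following consequence of~\eqref{e:A}. For $\psi\in\Gamma_n$ and $\phi\in\Gamma_{n+1}$,
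\begin{equation}\label{e:basic}
|\langle\phi,\sA[V]\psi\rangle|\lesssim n^{3/2}\int|\bar p|\,|V(q,p-q)|\,|\psi(p,\br)|\,|\phi(q,p-q,\br)|\,\dd q\,\dd p\,\dd\br ,
\end{equation}
where $\br$ collects the $n-1$ spectator momenta.

\begin{lemma}\label{l:vertex}
For $\psi\in\Gamma_n$ and $x>0$, we have $\|A\psi\|\lesssim n^{3/2}\|\psi\|$, $\|A\psi\|\lesssim n\|X^{1/2}\psi\|$ and
\[
\|A\psi\|_{-1,x}^2\lesssim n\log(e+n/x)\,\|X^{1/2}\psi\|^2 .
\]
\end{lemma}
\begin{proof}
By symmetry, $\int\bar p^{\,2}|\psi|^2=\frac2n\|X^{1/2}\psi\|^2$ and $\int(\frac xn+\omega(q))|\phi|^2\le\frac1n\|\phi\|_{1,x}^2$. Apply Cauchy--Schwarz to~\eqref{e:basic} with the weight $\frac xn+\omega(q)$, and use $\int\theta(q)^2(\frac xn+\omega(q))^{-1}\dd q\lesssim\log(e+n/x)$. This gives the last bound. The first two follow with the weight $1$, since $\theta$ is a Schwartz function.
\end{proof}

\subsection{The resolvent and its continued fraction}

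Until the end of Section~\ref{s:est}, $z$ is a complex number and $x=\Re z>0$. Let $\cL_n$ be the compression of $-E+A-A^*$ to $\bigoplus_{m\ge n}\Gamma_m$. By Lemma~\ref{l:vertex}, it maps $\cK_1$ to $\cK_{-1}$. If $v\in\cK_1$ solves $(z-\cL_n)v=f$ and $w$ is a bounded real multiplier, then testing against $w^2v$ gives
\begin{equation}\label{e:weighted}
\|wv\|_{1,x}^2=\Re\langle wv,wf\rangle+\Re\langle v,[w^2,A]v\rangle .
\end{equation}

\begin{lemma}\label{l:res}
For $f\in\cK_{-1}$ with components in the chaoses $m\geq n$, the equation $(z-\cL_n)v=f$ has a unique solution $v=R_n(z)f$ in $\cK_1$. It satisfies
\[
\|v\|_{1,x}^2=\Re\langle v,f\rangle\le\|f\|_{-1,x}^2,\qquad \|\cN^kv\|_{1,x}\lesssim_k\ell_x^k\,\|\cN^kf\|_{-1,x}.
\]
On $\cK_0$, the operator $R_1(z)$ coincides with the resolvent of $\cL$.
\end{lemma}
\begin{proof}
Uniqueness and the first bound are~\eqref{e:weighted} with $w=1$. For existence, truncate the equation at chaos $N$. Then $A-A^*$ becomes bounded and skew-adjoint, so a solution exists and satisfies~\eqref{e:weighted}. Take $w=(\cN+N_0)^k$. By Lemma~\ref{l:vertex}, the commutator term is at most
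\[
C_k\sup_{m\ge1}\frac{\sqrt{m\log(e+m/x)}}{m+N_0}\,\|wv\|_{1,x}^2\le\frac12\|wv\|_{1,x}^2,
\]
provided $N_0$ is a large $k$-dependent multiple of $\ell_x$. This proves the second bound uniformly in $N$, and we pass to a weak limit. If $f\in\cK_0$, then $(z+E)v=f+(A-A^*)v\in\cK_0$, so $v\in\cK_2$ and (F2) applies.
\end{proof}

The resolvent identity shows that $R_n$ is holomorphic, with $R_n'=-R_n^2$. We also have $R_n(z)^*=(-1)^\cN R_n(\bar z)(-1)^\cN$. Define on $\Gamma_n$
\[
G_n(z)=\Pi_nR_n(z)\Pi_n,\qquad H_n(z)=A^*G_{n+1}(z)A .
\]
We call $H_n$ the \emph{self-energy}. It satisfies $H_n(z)^*=H_n(\bar z)$, $\Re H_n\ge0$ and $[H_n]\lesssim_n\ell_x$. Separating the lowest chaos in the equation $(z-\cL_n)v=f$, for $f\in\Gamma_n$, we obtain
\begin{equation}\label{e:cf}
G_n=(z+E+H_n)^{-1},\qquad R_nf=G_nf+R_{n+1}AG_nf,\qquad R_1f=R_nf-R_1A^*G_nf .
\end{equation}
The last identity holds because $(z-\cL_1)R_nf=f+A^*G_nf$.

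\subsection{Heuristics, novelties and roadmap}

This subsection is only motivation. By~\eqref{e:cf}, the self-energies satisfy $H_n=A^*(z+E+H_{n+1})^{-1}A$. If $X+H_{n+1}$ is approximately $D_{n+1}X$ at the logarithmic scale $\ell$, this becomes
\[
D_n(\ell)\approx1+\frac{\lambda^2}{\pi}\int_0^\ell D_{n+1}(\ell')^{-1/2}\,\dd\ell' .
\]
An error of order one made at the microscopic scale is damped to $\ell^{-1/3}$ if it is the same for all $n$. If it alternates with $n$, it is amplified to $\ell^{1/3}$. An argument that only bounds the size of microscopic errors cannot distinguish these cases. To reach Theorem~\ref{th:D}, we must show that the microscopic contribution is the same in every chaos, without computing it.

We do this in three steps. First, if the energy is much smaller than $\Re z$, then $H_n(z)$ is close to $(\hD(z)-1)X$, with the \emph{same exact number} $\hD(z)$ for all $n$. This is the Cluster Lemma. Second, moving $z$ down to a smaller value only affects momenta in a window of logarithmic width $h$, as soon as $h\gg\sqrt\ell$. This is the Decoupling Lemma. Third, inside the window the non-linearity has relative size at most $h/\hD$. As $\hD\asymp\ell^{2/3}$, we can choose $\sqrt\ell\ll h\ll\hD$, and perturbation theory then applies to any order.

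\section{Estimates on the resolvent in Fock spaces}\label{s:est}

\subsection{The one-particle self-energy}

Define $T\colon\Gamma_1\to\Gamma_2$ by $T\psi(q,q')=\frac\lambda\pi V_\rho(q,q')\psi(q+q')$, so that $\|T\psi\|_{-1,x}^2\lesssim\ell_x\|\psi\|^2$. The operator $T^*G_2(z)T$ is translation invariant. It is therefore a multiplier $\sigma(z,p)$, with $|\sigma|\lesssim\ell_x$, and $H_1(z)=\sigma(z,p)X$.

\begin{lemma}\label{l:one}
The function $\sigma(z,\cdot)$ has a version with Lipschitz constant at most $C\ell_x^Cx^{-1/2}$. The function $tD_{1,1}(t)$ is continuous and $O(t+t^2)$, and
\[
\hD(z)=1+\sigma(z,0).
\]
\end{lemma}
\begin{proof}
We work in position variables $y_1,\dots,y_n$. Let $y_*\in\R^2$ be their coordinatewise maximum. For $k\in\R^2$ with $|k|^2\le x$, let $U$ be the multiplication by $e^{\ii k\cdot y_*}$. This is a unitary operator on each $\Gamma_n$, and on $\Gamma_1$ it shifts the momentum by $k$. Since $|\nabla(k\cdot y_*)|=|k|$ almost everywhere, $U$ is uniformly bounded for the norms $\|\cdot\|_{\pm1,x}$, and
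\[
|\langle\phi,[U,E]\psi\rangle|\lesssim|k|\,(\|\phi\|\|\nabla\psi\|+\|\nabla\phi\|\|\psi\|)\lesssim|k|x^{-1/2}\|\phi\|_{1,x}\|\psi\|_{1,x}.
\]

The kernel of $T$ is a constant times $\int\rho(y_1-w)\rho(y_2-w)\rho(y-w)\,\dd w$. On its support, replacing the particle $y$ by $y_1,y_2$ moves $y_*$ by a bounded amount. By Schur's test, $\|[U,T\otimes1]\|\lesssim|k|$ uniformly in $n$. On $\Gamma_n$ we have $A=-\frac12n\sqrt{n+1}\,\Sym\,(T\partial_1\otimes1)$, and
\[
[U,T\partial_1\otimes 1]=[U,T\otimes1]\,\partial_1-(T\otimes1)\,(\partial_1U).
\]
Hence
\[
\|[U,A]\psi\|_{-1,x}\lesssim n^{3/2}\big(|k|x^{-1/2}\|\partial_1\psi\|+\ell_x^{1/2}|k|\,\|\psi\|\big)\lesssim n^{3/2}\ell_x^{1/2}|k|x^{-1/2}\|\psi\|_{1,x}.
\]
The commutator with $A^*$ is treated by taking adjoints. Now
\[
[U,T^*R_2T]=[U,T^*]R_2T+T^*R_2[U,\cL_2]R_2T+T^*R_2[U,T].
\]
By Lemma~\ref{l:res}, whose second bound absorbs the powers of $n$, this operator has norm at most $C\ell_x^C|k|x^{-1/2}$. Its norm equals $\|\sigma(z,\cdot+k)-\sigma(z,\cdot)\|_\infty$, which proves the first claim.

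Next, let $c(t,p)$ be the multiplier of $\Pi_1P_t\Pi_1$. Up to the sign of $p$, the Fourier transform of $S(t,\cdot)$ is $\theta(p)^2c(t,p)$, so $c(t,\cdot)$ is smooth near $0$ by (F1). For $\psi\in\Gamma_1$ supported in the unit ball, the function $\langle\psi,P_t\psi\rangle$ has derivative $-\|E^{1/2}\psi\|^2$ at $t=0$. Its second derivative is $\langle\cL^*\psi,P_t\cL\psi\rangle=O(\|E^{1/2}\psi\|^2)$, by Lemma~\ref{l:vertex}. Thus, for small $p$ and $t'\le t$,
\[
|c(t,p)-c(t',p)|\lesssim|p|^2(1+t)(t-t').
\]
It follows that $tD_{1,1}(t)=\lim_{s\to0}2s^{-2}(1-c(t,(s,0)))$, and that this function is continuous and $O(t+t^2)$. By~\eqref{e:cf}, the Laplace transform of $c(\cdot,(s,0))$ is $(z+\frac12s^2(1+\sigma(z,(s,0))))^{-1}$. The last claim follows by dominated convergence.
\end{proof}

In particular $|\hD(z)|\lesssim\ell_x$, and $\hD(\mu)\ge1$ for $\mu>0$. By (F3), $\hD(\mu)\sim C_\eff(\log\frac1\mu)^{2/3}$ as $\mu\downarrow0$, which justifies the asymptotics in~\eqref{e:g}.

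\subsection{The Cluster Lemma}

\begin{lemma}[The Cluster Lemma]\label{l:cluster}
Let $n\ge1$ and $0<\kappa\le x$. Then
\[
\big[\big(H_n(z)-(\hD(z)-1)X\big)\one_{E\le\kappa}\big]\le C_n\,\ell_x^{C_n}\sqrt{\kappa/x}.
\]
\end{lemma}
\begin{proof}
On $\Gamma_n$, let $\widetilde H$ be the multiplier $\sum_i\frac12\bar p_i^{\,2}\sigma(z,p_i)$. By Lemma~\ref{l:one}, the bound holds with $\widetilde H$ in place of $H_n$. It remains to compare the two operators for $n\ge2$. Constants in this proof depend on $n$.

Let $\sm=\binom{l+l'}{l}^{1/2}\Sym\colon\Gamma_l\otimes\Gamma_{l'}\to\Gamma_{l+l'}$ be the Wick product. It satisfies $\sa_q\sm=\sm(\sa_q\otimes1+1\otimes\sa_q)$ and $\sa_q^*\sm=\sm(\sa_q^*\otimes1)=\sm(1\otimes\sa_q^*)$. Hence $E$, $X$ and $A$ obey the Leibniz rule, while
\[
A^*\sm=\sm\,(A^*\otimes1+1\otimes A^*+\mathcal C),\qquad
\mathcal C=\frac{\ii\lambda}{\pi}\iint(\bar q+\bar q')V_\rho(q,q')\,\sa^*_{q+q'}\sa_q\otimes\sa_{q'}\,\dd q\,\dd q' .
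\]

Take $F\in\Gamma_n$ supported in $\{E\le\kappa\}$, and view it in $\Gamma_1\otimes\Gamma_{n-1}$. We dress its first particle with the one-particle corrector:
\[
\Psi=\sqrt n\,(R_2(z)A\otimes1)F,\qquad\Phi=\sm\Psi\in\bigoplus_{m>n}\Gamma_m .
\]
On $\Gamma_1$ we have $(z-\cL_1)R_2A=A+H_1$. Moreover $\sqrt n\,\sm(A\otimes1)F=AF$ and $\sqrt n\,\sm(H_1\otimes1)F=\widetilde HF$. Therefore
\[
(z-\cL_1)\Phi=AF+\widetilde HF+\mathcal R_1+\mathcal R_2,\qquad
\mathcal R_1=\sm(1\otimes(E-A))\Psi,\quad\mathcal R_2=\sm(1\otimes A^*+\mathcal C)\Psi .
\]
Here $\mathcal R_1$ lies in the chaoses above $n$, and $\mathcal R_2$ in those from $n$ on. The component in $\Gamma_n$ reads $A^*\Pi_{n+1}\Phi=\widetilde HF+\Pi_n\mathcal R_2$. The other components give $R_{n+1}AF=\Phi-R_{n+1}(\mathcal R_1+(1-\Pi_n)\mathcal R_2)$. Thus
\begin{equation}\label{e:clusterid}
H_nF-\widetilde HF=\Pi_n\mathcal R_2-A^*\Pi_{n+1}R_{n+1}\big(\mathcal R_1+(1-\Pi_n)\mathcal R_2\big).
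\end{equation}

By Lemmas~\ref{l:vertex} and~\ref{l:res}, for every $k$,
\begin{equation}\label{e:Psi}
\|(\cN^k\otimes1)\Psi\|\lesssim_k\ell_x^{k+1/2}x^{-1/2}\|X^{1/2}F\| .
\end{equation}
The second factor of $\Psi$ has energy at most $\kappa$. On $\Gamma_l\otimes\Gamma_{l'}$ with $l'\le n$, the norm of $\sm$ is $O(l^{n/2})$, and such powers of $l$ are absorbed by~\eqref{e:Psi}. The total energy dominates that of the second factor, so Lemma~\ref{l:vertex} gives
\[
\|\mathcal R_1\|_{-1,x}\lesssim\big(\kappa x^{-1/2}+\sqrt{\kappa\ell_x}\big)\|(\cN^n\otimes1)\Psi\|\lesssim\ell_x^C\sqrt{\kappa/x}\,\|X^{1/2}F\| .
\]
Both terms of $\mathcal R_2$ annihilate a momentum $q'$ of the second factor, which lies in a disc of area $2\pi\kappa$. Both also create a momentum $q+q'$ with the coefficient $\bar q+\bar q'$. Cauchy--Schwarz in $(q,q')$ therefore gives, for every $\phi$,
\[
|\langle\phi,\mathcal R_2\rangle|\lesssim\sqrt\kappa\,\|X^{1/2}\phi\|\,\|(\cN^n\otimes1)\Psi\|\lesssim\ell_x^C\sqrt{\kappa/x}\,\|X^{1/2}\phi\|\,\|X^{1/2}F\| .
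\]
We conclude by testing~\eqref{e:clusterid} against $\phi\in\Gamma_n$, using Lemmas~\ref{l:vertex} and~\ref{l:res} for the last term.
\end{proof}

\subsection{The Decoupling Lemma}

The next estimate says that a source at high energy produces little response at low energy. A power of $E$ is not a usable weight for this, because one splitting can change $E$ by a huge factor. We use instead an order statistic of the momenta, which most splittings leave unchanged.

\begin{lemma}[The Decoupling Lemma]\label{l:dec}
For $n\ge2$ there is $c_n\in(0,\frac18]$ with the following property. Let $0\le\alpha\le c_n\ell_x^{-1/2}$ and $\Lambda\ge1$, and let $f\in\Gamma_n$ be supported in $\{\omega(p_1+\dots+p_n)\le\Lambda x\}$. Then
\[
\|R_n(z)f\|_{1-\alpha,x}\lesssim_{n,\Lambda}\|f\|_{-1-\alpha,x}.
\]
\end{lemma}
\begin{proof}
Set $k=n-1$. For a configuration of $l\ge n$ momenta, let $W$ be the maximum of $x$ and the $k$-th smallest of the numbers $\omega(p_i)$. Clearly $W\le x+E$. On the support of $f$, the largest momentum is controlled by the total momentum and the other $k$ momenta, so there $W\gtrsim_{n,\Lambda}x+E$. Let $w=W^{-\alpha/2}$ and $v=R_n(z)f$. It suffices to prove that $\|wv\|_{1,x}\le2\|wf\|_{-1,x}$.

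We use~\eqref{e:weighted}. Consider a splitting $(p,\br)\mapsto(q,p-q,\br)$, and let $W$ and $W'$ be the weights before and after it. As a form in $wv$, the commutator $[w^2,A]$ has the kernel of $A$ multiplied by $2\sinh(\frac\alpha2\log\frac W{W'})$. For $\alpha\le\frac18$, this factor is at most $16\alpha J$ in modulus, where
\[
J=\Big(\frac W{W'}\vee\frac{W'}W\Big)^{1/8}\one_{W\neq W'}.
\]
We claim that for $\psi\in\Gamma_l$ and $\phi\in\Gamma_{l+1}$, uniformly in $l\ge n$,
\begin{equation}\label{e:claim}
l^{3/2}\int J\,|p|\,|V_\rho(q,p-q)|\,|\psi(p,\br)|\,|\phi(q,p-q,\br)|\lesssim_n\ell_x^{1/2}\|E^{1/2}\psi\|\,\|E^{1/2}\phi\| .
\end{equation}
Given the claim, the commutator term in~\eqref{e:weighted} is at most $C_n\alpha\ell_x^{1/2}\|wv\|_{1,x}^2$, and the lemma follows for $c_n$ small.

Let $s=s(\br)$ be the $k$-th smallest energy among the $l-1\ge k$ spectators. At least $l-k$ spectators have energy at least $s$, so $s\le nE(\br)/l$. Adding particles cannot increase the $k$-th smallest energy. Hence $W\neq W'$ forces $s>x$ and $W,W'\le s$. At most $k-1$ spectators have energy below $s$, so
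\[
W\ge s\wedge\omega(p),\qquad W'\ge s\wedge\omega(q)\wedge\omega(p-q).
\]
In any configuration, at most $k$ particles have the property that at most $k-1$ others have equal or smaller energy. If $\omega(p)<s$, then $p$ has this property in $(p,\br)$. If $\omega(q)<s$, then $q$ has it in $(q,p-q,\br)$, with $k+1$ in place of $k$. The symmetry of $\psi$ and $\phi$ and the bound $s\le nE/l$ then give
\begin{equation}\label{e:count}
\int\one_{\omega(p)<s}\,s\,|\psi|^2\lesssim_nl^{-2}\|E^{1/2}\psi\|^2,\qquad
\int\one_{\omega(q)<s}\,s\,|\phi|^2\lesssim_nl^{-2}\|E^{1/2}\phi\|^2 .
\end{equation}
We now split the integral in~\eqref{e:claim} into two regions.

\emph{The region $W<W'$.} Here $\omega(p)<s$ and $J|p|\le(s/\omega(p))^{1/8}|p|\le\sqrt{2s}$. By Cauchy--Schwarz, the contribution is at most a constant times
\[
l^{3/2}\Big(\int\one_{\omega(p)<s}\,s|\psi|^2\int\frac{\theta(q)^2\,\dd q}{x+\omega(q)}\Big)^{1/2}\Big(\int\one_{x<s}\,(s+\omega(q))|\phi|^2\Big)^{1/2}.
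\]
The first bracket is $O(\ell_xl^{-2}\|E^{1/2}\psi\|^2)$ by~\eqref{e:count}, and the second is $O(l^{-1}\|E^{1/2}\phi\|^2)$.

\emph{The region $W'<W$.} By the symmetry $q\leftrightarrow p-q$, we may assume $\omega(q)\le\omega(p-q)$. Then $\omega(q)<s$ and $J\le(s/\omega(q))^{1/8}$. The contribution is at most a constant times
\[
l^{3/2}\Big(\int|p|^2|\psi|^2\,\frac1s\int_{\omega(q)<s}\Big(\frac s{\omega(q)}\Big)^{1/4}\dd q\Big)^{1/2}\Big(\int\one_{\omega(q)<s}\,s|\phi|^2\Big)^{1/2}.
\]
The first bracket is $O(l^{-1}\|E^{1/2}\psi\|^2)$, and the second is $O(l^{-2}\|E^{1/2}\phi\|^2)$ by~\eqref{e:count}. In both regions the powers of $l$ cancel, which proves~\eqref{e:claim}.
\end{proof}

\section{The resolvent and its expansion}\label{s:exp}

\subsection{Rescaling and localisation}

Let $\mu$ be small, and set
\[
\ell=\log\frac1\mu,\qquad d=\hD(\mu)\asymp\ell^{2/3},\qquad g=g(\mu)\asymp\ell^{-1},\qquad\delta(\zeta)=\frac{\hD(\mu\zeta)}{d}.
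\]
We introduce a window parameter $h$ and a cut-off $M$, with
\begin{equation}\label{e:h}
\ell^{5/9}\le h\le\ell^{3/5},\qquad M=\exp\big((\log h)^2\big).
\end{equation}
All estimates below hold for $\mu$ small enough and are uniform in $h$. Constants, and the threshold for $\mu$, may depend on the fixed integers $n,j,k,K$ and on $\Lambda$. A quantity is \emph{negligible}, and is denoted by $\eps$, if it is $O(\exp(-\ell^c))$ for some $c>0$. Multiplication by powers of $\ell$ or $M$ preserves this property.

Let $\cU$ be the unitary map on $\Gamma$ induced by measuring the two coordinates of each momentum in units of $\sqrt{\mu/d}$ and $\sqrt\mu$. A change of variables in~\eqref{e:A} gives
\[
\cL^\mu:=\mu^{-1}\cU\cL\,\cU^{-1}=-(d^{-1}X+Y)+A^\mu-(A^\mu)^*,\qquad A^\mu=\sqrt g\,\sA[V^\mu],
\]
where $V^\mu$ is $V_\rho$ in the new units. This is the generator of~\eqref{e:scaling} for $\tau=1/\mu$. Let $R_n^\mu(\zeta)$, $G_n^\mu(\zeta)$ and $H_n^\mu(\zeta)$ be the operators of Section~\ref{s:prel} built from $\cL^\mu$; they correspond to $z=\mu\zeta$. Then
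\[
G_n^\mu(\zeta)=(\zeta+E+\Sigma_n(\zeta))^{-1},\qquad\Sigma_n(\zeta):=H_n^\mu(\zeta)-(1-d^{-1})X .
\]
From now on we restrict all operators to the invariant subspace where $\omega(p_1+\dots+p_n)\le\Lambda^2$, for a fixed $\Lambda\geq1$.

We have $E/d\le d^{-1}X+Y\le E$ and $d\le\ell$, so the previous estimates survive the rescaling at the cost of powers of $\ell$. Precisely, let $x=\Re\zeta\ge\frac12$. Then $[H_n^\mu]\lesssim\ell$ and $\|A^\mu\psi\|_{-1}\lesssim\ell\|X^{1/2}\psi\|$ on $\Gamma_n$, and $\|R_n^\mu f\|_{1,x}\le\ell\|f\|_{-1,x}$. The Cluster and Decoupling Lemmas become
\begin{align}
\big[\big(\Sigma_n(\zeta)-(\delta(\zeta)-1)X\big)\one_{E\le\kappa}\big]&\lesssim\ell^C\sqrt{\kappa/x}&&(n\ge1,\ \kappa\le x),\label{e:CL}\\
\|R_n^\mu(\zeta)f\|_{1-\alpha,x}&\lesssim\ell\,\|f\|_{-1-\alpha,x}&&(n\ge2,\ f\in\Gamma_n),\label{e:DL}
\end{align}
with $\alpha=c_n(2\ell)^{-1/2}$. The lower bound on $h$ in~\eqref{e:h} makes $e^{-\alpha h/2}$ negligible.

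For $j\ge1$, define
\[
\chi_j=\one_{E\le e^{jh}},\qquad\Omega_j=\big\{\zeta:\tfrac12\le\Re\zeta\le e^{jh},\ |\zeta|\le M\Re\zeta\big\}.
\]
On $\chi_j\Gamma_n$, set $\Sigma_{n,j}=\chi_j\Sigma_n\chi_j$ and $G_{n,j}=(\zeta+E+\Sigma_{n,j})^{-1}$. The inverse exists because $\Re H_n^\mu\ge0$ implies
\begin{equation}\label{e:coercive}
\Re\,(\zeta+E+\Sigma_{n,j})\ge\tfrac12+d^{-1}X+Y .
\end{equation}
Cauchy--Schwarz in~\eqref{e:basic}, with $q$ restricted to the disc $\omega(q)\le e^{jh}$, gives for $\psi\in\Gamma_n$
\begin{equation}\label{e:window}
\|\chi_j\sA\psi\|_{-1}^2\lesssim h\|X^{1/2}\psi\|^2,\qquad
\|(1+d^{-1}X+Y)^{-1/2}\chi_j\sA\psi\|^2\lesssim h\sqrt d\,\|X^{1/2}\psi\|^2 .
\end{equation}
On the range of $\chi_j$ we have $|V^\mu-1|\lesssim\mu e^{jh}$. The same argument therefore yields
\begin{equation}\label{e:Vone}
\|\chi_j(A^\mu-\sqrt g\,\sA)\psi\|_{-1}\le\eps\|X^{1/2}\psi\| .
\end{equation}

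\begin{lemma}\label{l:loc}
For $\zeta\in\Omega_j$ and $f\in\Gamma_n$,
\begin{align}
\sqrt{\Re\zeta}\;\|R_n^\mu(\zeta)(1-\chi_{j+1})f\|&\le\eps\|f\|_{-1}&&(n\ge2),\label{e:loc1}\\
\|(G_n^\mu(\zeta)-G_{n,j+1}(\zeta))\chi_jf\|_1&\le\eps\|f\|_{-1}&&(n\ge1).\label{e:loc2}
\end{align}
\end{lemma}
\begin{proof}
For $n=1$ all the operators are multipliers, and the left side of~\eqref{e:loc2} vanishes. Let $n\ge2$, $x=\Re\zeta\le e^{jh}$ and $v=R_n^\mu(\zeta)(1-\chi_{j+1})f$. By~\eqref{e:DL},
\[
\sqrt x\,\|v\|+\|\chi_jv\|_{1,x}\lesssim e^{jh\alpha/2}\|v\|_{1-\alpha,x}\lesssim\ell e^{-h\alpha/2}\|f\|_{-1,x}.
\]
This proves~\eqref{e:loc1}. Since $G_n^\mu(\zeta)^*=G_n^\mu(\bar\zeta)$, it also shows by duality that $v'=G_n^\mu(\zeta)\chi_jf$ satisfies $\|(1-\chi_{j+1})v'\|_1\le\eps\|f\|_{-1}$. Projecting the equation for $v'$, we find
\[
(\zeta+E+\Sigma_{n,j+1})\chi_{j+1}v'=\chi_jf-\chi_{j+1}H_n^\mu(1-\chi_{j+1})v'.
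\]
Now~\eqref{e:loc2} follows from~\eqref{e:coercive} and $[H_n^\mu]\lesssim\ell$.
\end{proof}

\subsection{A closed system for the self-energies}

For each $h$, fix a universal $\psi_h\in\Gamma_1$ supported in $\{E\le e^{-h}\}$, with $\|X^{1/2}\psi_h\|=1$. Set $\zeta_j=e^{(j+1)h}$ and, on $\chi_j\Gamma_n$,
\begin{equation}\label{e:B}
\sB_{n,j}(\zeta)=\chi_j\sA^*\chi_{j+2}\big(G_{n+1,j+3}(\zeta)-G_{n+1,j+3}(\zeta_j)\big)\chi_{j+2}\sA\chi_j .
\end{equation}
In the next proposition, $\lambda$ and $\rho$ enter the equations only through $g$.

\begin{proposition}\label{p:closed}
Uniformly in $\zeta\in\Omega_j$,
\begin{gather}
\big[\Sigma_{n,j}(\zeta)-g\,\sB_{n,j}(\zeta)+g\,\langle\psi_h,\sB_{1,j}(1)\psi_h\rangle X\big]\le\eps,\label{e:closed}\\
\big|\delta(\zeta)-1-\langle\psi_h,\Sigma_{1,j}(\zeta)\psi_h\rangle\big|\le\eps .\label{e:delta}
\end{gather}
\end{proposition}
\begin{proof}
The second bound is~\eqref{e:CL} with $n=1$ and $\kappa=e^{-h}$. For the first, we start from
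\[
\Sigma_n(\zeta)-\Sigma_n(\zeta_j)=(A^\mu)^*\big(G_{n+1}^\mu(\zeta)-G_{n+1}^\mu(\zeta_j)\big)A^\mu .
\]
Join $\zeta$ to $\zeta_j$ by a vertical segment followed by a horizontal one. This path lies in $\Omega_{j+1}$, and along it $\int|\dd\zeta'|/\Re\zeta'\lesssim M+h$. For $f,f'\in\Gamma_{n+1}$,
\[
\big|\langle f',(G_{n+1}^\mu(\zeta)-G_{n+1}^\mu(\zeta_j))f\rangle\big|\le\int\|R_{n+1}^\mu(\bar\zeta')f'\|\,\|R_{n+1}^\mu(\zeta')f\|\,|\dd\zeta'| .
\]
By~\eqref{e:loc1}, the right side is at most $\eps\|f\|_{-1}\|f'\|_{-1}$ whenever $f$ or $f'$ is in the range of $1-\chi_{j+2}$. We may thus insert $\chi_{j+2}$ on both sides of the difference of resolvents. We then replace $G_{n+1}^\mu$ by $G_{n+1,j+3}$ using~\eqref{e:loc2}, and $A^\mu$ by $\sqrt g\,\sA$ using~\eqref{e:Vone}. Finally, we evaluate $\Sigma_{n,j}(\zeta_j)$ by~\eqref{e:CL} with $\kappa=e^{jh}$. The result is
\[
\big[\Sigma_{n,j}(\zeta)-(\delta(\zeta_j)-1)X-g\,\sB_{n,j}(\zeta)\big]\le\eps .
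\]
Take here $n=1$ and $\zeta=1$, and test against $\psi_h$. By~\eqref{e:delta} and $\delta(1)=1$, we get $|\delta(\zeta_j)-1+g\langle\psi_h,\sB_{1,j}(1)\psi_h\rangle|\le\eps$. Substituting this back gives~\eqref{e:closed}.
\end{proof}

We now solve~\eqref{e:closed} as a formal power series in $g$. On $\chi_j\Gamma_n$, and for $\Re\zeta\ge\frac12$, define recursively
\begin{equation}\label{e:rec}
\begin{gathered}
G^{[0]}_{n,j}=(\zeta+E)^{-1},\qquad G^{[k]}_{n,j}=-G^{[0]}_{n,j}\sum_{i=1}^k\Sigma^{[i]}_{n,j}G^{[k-i]}_{n,j},\\
\Sigma^{[k+1]}_{n,j}(\zeta)=\sB^{[k]}_{n,j}(\zeta)-\langle\psi_h,\sB^{[k]}_{1,j}(1)\psi_h\rangle X,
\end{gathered}
\end{equation}
where $\sB^{[k]}$ is given by~\eqref{e:B} with $G^{[k]}$ in place of $G$. These operators are holomorphic in $\zeta$. They depend on $h$, but not on $\mu$, $\lambda$ or $\rho$. Let $\|G\|_*$ denote the operator norm from $\|\cdot\|_{-1}$ to $\|\cdot\|_1$. By~\eqref{e:window} and induction, $[\Sigma^{[k]}_{n,j}]+\|G^{[k]}_{n,j}\|_*\lesssim h^k$.

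\begin{theorem}\label{th:res}
For all $n,j\ge1$ and $K\ge0$, uniformly in $\zeta\in\Omega_j$,
\begin{equation}\label{e:expansion}
\Big[\Sigma_{n,j}(\zeta)-\sum_{k=1}^Kg^k\Sigma^{[k]}_{n,j}(\zeta)\Big]+\Big\|G_{n,j}(\zeta)-\sum_{k=0}^Kg^kG^{[k]}_{n,j}(\zeta)\Big\|_*\lesssim(gh)^{K+1}.
\end{equation}
\end{theorem}
\begin{proof}
By~\eqref{e:coercive} and the second bound in~\eqref{e:window}, we have $[\sB_{n,j}]\lesssim h\sqrt d$. Hence~\eqref{e:closed} and the upper bound in~\eqref{e:h} give
\[
[\Sigma_{n,j}]\lesssim gh\sqrt d+\eps\lesssim h/d\lesssim\ell^{-1/15}.
\]
Since $\|(\zeta+E)^{-1}\|_*\le2$, the Neumann series for $G_{n,j}$ in powers of $\Sigma_{n,j}$ converges, and $\|G_{n,j}\|_*\lesssim1$. The first bound in~\eqref{e:window} now yields $[\sB_{n,j}]\lesssim h$, so that $[\Sigma_{n,j}]\lesssim gh$. This is the estimate on $\Sigma$ for $K=0$.

Suppose that the estimate on $\Sigma$ holds at order $K$, for all $n$ and $j$. The Neumann series then gives the estimate on $G$ at order $K$. By~\eqref{e:window},
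\[
\Big[\sB_{n,j}-\sum_{k\le K}g^k\sB^{[k]}_{n,j}\Big]\lesssim h\,(gh)^{K+1}.
\]
Inserting this in~\eqref{e:closed} gives the estimate on $\Sigma$ at order $K+1$. For given $n,j,K$, only finitely many indices are used, so one threshold for $\mu$ suffices.
\end{proof}

\subsection{Removing the window}

The coefficients in~\eqref{e:expansion} depend on $h$, whereas the observables we wish to expand do not. This alone forces their coefficients to converge, so no diagram needs to be renormalised by hand.

\begin{lemma}\label{l:soft}
Let $Q(\mu)$ and $q_k(h)$, $k\ge0$, take values in a fixed Banach space. Suppose that for every $K$, uniformly in $h$ satisfying~\eqref{e:h},
\[
\Big\|Q(\mu)-\sum_{k\le K}g^{k/2}q_k(h)\Big\|\lesssim_Kh\,(gh)^{(K+1)/2}.
\]
Then the limits $q_k=\lim_{h\to\infty}q_k(h)$ exist, and $\|Q(\mu)-\sum_{k\le K}g^{k/2}q_k\|\lesssim_Kg^{(K+1)/2}$ for every $K$.
\end{lemma}
\begin{proof}
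Let $h$ be large and $h'\in[h,2h]$. For $i=1,\dots,K+1$, choose $\mu_i$ with $\log(1/\mu_i)=i\,h^{7/4}$, and put $g_i=g(\mu_i)$. Both $h$ and $h'$ satisfy~\eqref{e:h} for $\mu_i$. Therefore
\[
\Big\|\sum_{k\le K}g_i^{k/2}\big(q_k(h)-q_k(h')\big)\Big\|\lesssim h^{1-3(K+1)/8}.
\]
By~\eqref{e:g}, the numbers $h^{7/8}g_i^{1/2}$ converge to the distinct limits $\sqrt{2/(3i)}$. Inverting the Vandermonde matrix gives $\|q_k(h)-q_k(h')\|\lesssim h^{1+7k/8-3(K+1)/8}$. As $K$ is arbitrary, a dyadic sum shows that $q_k(h)$ converges faster than any power of $1/h$. To finish, apply the hypothesis at an order much larger than $K$ and use $gh\lesssim\ell^{-2/5}$.
\end{proof}

\section{The superdiffusive Central Limit Theorem to all orders}\label{s:CLT}

\begin{proof}[Proof of Theorem~\ref{th:CLT}]
Let $\mu=1/\tau$, so that $P_t^\tau$ has generator $\cL^\mu$. It suffices to consider $F\in\cV_\Lambda\cap\Gamma_n$ with $\|F\|=1$. Such an $F$ satisfies our restriction on the total momentum, and $F=\chi_1F$.

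\smallskip
\noindent\emph{Step 1: the resolvent in $L^2$.} Let $\Re\zeta=1$ and $|\zeta|\le M$. For $f\in\chi_j\Gamma_m$, put $v=G_{m,j+1}f$. By~\eqref{e:cf}, Lemma~\ref{l:loc} and~\eqref{e:Vone}, the identities
\begin{equation}\label{e:updown}
R_m^\mu f=v+\sqrt g\,R_{m+1}^\mu\chi_{j+2}\sA v,\qquad R_1^\mu f=R_m^\mu f-\sqrt g\,R_1^\mu\sA^*v
\end{equation}
hold up to errors of norm at most $\eps\|f\|_{-1}$. Merging two momenta at most doubles the energy, so $\sA^*v\in\chi_{j+2}\Gamma_{m-1}$. By~\eqref{e:window} and its dual,
\[
\|\chi_{j+2}\sA v\|_{-1}+\|\sA^*v\|_{-1}\lesssim\sqrt h\,\|v\|_1\lesssim\sqrt h\,\|f\|_{-1}.
\]
Moreover, Lemma~\ref{l:res}, \eqref{e:loc2} and Theorem~\ref{th:res} give
\[
\|R_m^\mu f\|^2\le\Re\langle f,G_m^\mu f\rangle\lesssim\|f\|_{-1}^2 .
\]
Iterating the second identity in~\eqref{e:updown}, we get $\|R_1^\mu f\|\lesssim\|f\|_{-1}$ as well.

We now iterate both identities, starting from $f=F$, until each term that still contains a resolvent $R^\mu$ carries $K+1$ factors $\sqrt g$. Those terms are $O((gh)^{(K+1)/2}\|G_{n,2}F\|_1)$. The others are finite products of the operators $G_{m,j}$, $\chi_j\sA$ and $\sA^*$, in which we insert the expansion~\eqref{e:expansion}. Every term begins with
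\[
G_{n,2}F=(1-G_{n,2}\Sigma_{n,2})(\zeta+E)^{-1}F,\qquad\|(\zeta+E)^{-1}F\|_1\lesssim|\zeta|^{-1}.
\]
All the remainders therefore gain a factor $|\zeta|^{-1}$. We obtain universal operators $\mathsf r_k(h,\zeta)$ such that
\begin{equation}\label{e:Rexp}
\Big\|R_1^\mu(\zeta)F-\sum_{k\le K}g^{k/2}\mathsf r_k(h,\zeta)F\Big\|\lesssim\frac{(gh)^{(K+1)/2}}{|\zeta|}.
\end{equation}
The first two are $\mathsf r_0=(\zeta+E)^{-1}$ and $\mathsf r_1=(\zeta+E)^{-1}(\chi_3\sA-\sA^*)(\zeta+E)^{-1}$.

\smallskip
\noindent\emph{Step 2: Laplace inversion.} The Laplace transform of $P_t^\tau F-F$ is
\[
R_1^\mu(\zeta)F-\zeta^{-1}F=\zeta^{-1}R_1^\mu(\zeta)\cL^\mu F ,
\]
and $\|\cL^\mu F\|_{-1}\lesssim\ell$. For $\phi\in\cK_0$, Lemma~\ref{l:res} and Fourier inversion for the positive definite extension of $e^{-t}\langle\phi,P_t^\tau\phi\rangle$ give
\[
\int_\R\|R_1^\mu(1+\ii y)^*\phi\|_1^2\,\dd y\le d\int_\R\Re\langle\phi,R_1^\mu(1+\ii y)\phi\rangle\,\dd y=\pi d\,\|\phi\|^2 .
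\]
By Cauchy--Schwarz, the inversion integral along $\Re\zeta=1$ converges absolutely when tested against $\phi$. Its part with $|\zeta|>M$ is $O(e^T\ell^2M^{-1/2}\|\phi\|)$, which is smaller than any power of $1/\ell$. On the remaining part we use~\eqref{e:Rexp} and $\log M\le h$.

This verifies the hypothesis of Lemma~\ref{l:soft} for $Q(\mu)=(P_t^\tau)_{t\le T}$, in the space of bounded functions of $t\le T$ with values in the bounded operators from $\cV_\Lambda$ to $\Gamma$. The coefficients are
\[
q_k(h)(t)=\one_{k=0}+\frac1{2\pi\ii}\int_{\Re\zeta=1,\,|\zeta|\le M}e^{\zeta t}\big(\mathsf r_k(h,\zeta)-\zeta^{-1}\one_{k=0}\big)\,\dd\zeta .
\]
Their limits $Q_k(t)$ are universal. They do not depend on $\Lambda$ or $T$, by uniqueness of asymptotic expansions. Finally, \eqref{e:basic} gives $\|(\zeta+E)^{-1}\sA\psi\|\lesssim|\zeta|^{-1/2}\|X^{1/2}\psi\|$, so that $\|\mathsf r_1F\|\lesssim|\zeta|^{-3/2}$ uniformly in $h$. Dominated convergence identifies $Q_0$ and $Q_1$ with the stated inverse Laplace transforms.
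\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rate}]
Let $c_\tau=\hD(1/\tau)/(\log\tau)^{2/3}$. By~\eqref{e:y} below, whose proof does not use this section,
\[
c_\tau=C_\eff+O(\log\log\tau/\log\tau).
\]
The semigroups $\widetilde P^\tau$ and $P^\tau$ are conjugate under a dilation of the first coordinate, which sends $X$ to $c_\tau X$ and $\sA$ to $c_\tau^{3/4}\sA$. Note that $c_\tau^{3/4}\sqrt{g(1/\tau)}=\lambda/\sqrt{\pi\log\tau}$. With $E_\tau=c_\tau X+Y$, Theorem~\ref{th:CLT} gives, uniformly for $t\le T$ and $F$ in the unit ball of $\cV_\Lambda$,
\[
\widetilde P_t^\tau F=e^{-tE_\tau}F+\frac\lambda{\sqrt{\pi\log\tau}}\int_0^te^{-(t-s)E_\tau}(\sA-\sA^*)e^{-sE_\tau}F\,\dd s+O\Big(\frac1{\log\tau}\Big).
\]
The first term differs from $P_t^\eff F$ by $O(|c_\tau-C_\eff|)=o((\log\tau)^{-1/2})$. The integrand is $O((t-s)^{-1/2})$ by~\eqref{e:basic}, so we may pass to the limit in the integral.

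To see that the limit is not zero, let $F_n$ be the highest non-zero chaos component of $F$. Evaluate the component of the limit in $\Gamma_{n+1}$ at $(q,p-q,\br)$, with $(p,\br)$ bounded and $|q|$ large. Only one pair in~\eqref{e:A} contributes, and it gives $\bar pF_n(p,\br)$ times a non-vanishing factor.

For the last claim, write $t=m+s$ with $m\in\mathbb N$ and $s\in[0,1)$. Telescoping and contractivity give
\[
\|\widetilde P_t^\tau F-P_t^\eff F\|\le\sum_{i=0}^m\sup_{s'\le1}\|(\widetilde P_{s'}^\tau-P_{s'}^\eff)P_i^\eff F\|\lesssim(\log\tau)^{-1/2}\sum_{i\ge0}\|P_i^\eff F\| .
\]
The last series converges when the kernels of $F$ vanish near the origin.
\end{proof}

\section{The large-scale behaviour of the Diffusion Matrix}\label{s:D}

We first derive the flow equation, together with the relation between $D_{1,1}$ and $\hD$.

\begin{proposition}\label{p:flow}
There are universal real numbers $\beta_k,\gamma_k$ such that for every $K$, as $\mu\downarrow0$ and with $g=g(\mu)$,
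\[
-\frac{\mu\hD'(\mu)}{\hD(\mu)}=\sum_{k=1}^K\beta_kg^k+O(g^{K+1}),\qquad
\frac{D_{1,1}(1/\mu)}{\hD(\mu)}=1+\sum_{k=1}^K\gamma_kg^k+O(g^{K+1}).
\]
Moreover, $\beta_1=1$ and $\beta_2=\frac12+\frac32\log\frac43$.
\end{proposition}
\begin{proof}
By~\eqref{e:delta} and Theorem~\ref{th:res}, uniformly in $\zeta\in\Omega_1$,
\begin{equation}\label{e:deltaexp}
\delta(\zeta)=1+\sum_{k=1}^Kg^k\delta_k(h,\zeta)+O((gh)^{K+1}),\qquad\delta_k(h,\zeta):=\langle\psi_h,\Sigma^{[k]}_{1,1}(\zeta)\psi_h\rangle .
\end{equation}
The first quantity in the statement equals $-\delta'(1)$. Since $\Omega_1$ contains the disc $|\zeta-1|\le\frac14$, Cauchy's estimate allows us to differentiate~\eqref{e:deltaexp} at $1$. Lemma~\ref{l:soft}, with vanishing odd coefficients, then gives the first expansion, with
\begin{equation}\label{e:beta}
\beta_k=-\lim_{h\to\infty}\partial_\zeta\delta_k(h,1).
\end{equation}

By Lemma~\ref{l:one}, $|\delta(\zeta)|\lesssim\ell$ on the line $\Re\zeta=1$, and Laplace inversion applies:
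\[
\frac{D_{1,1}(1/\mu)}{\hD(\mu)}=\frac1{2\pi\ii}\int_{\Re\zeta=1}e^\zeta\zeta^{-2}\delta(\zeta)\,\dd\zeta .
\]
The part with $|\zeta|>M$ is $O(\ell/M)$, which is smaller than any power of $1/\ell$. On the rest we insert~\eqref{e:deltaexp}. Lemma~\ref{l:soft} gives the second expansion, whose constant term is $\frac1{2\pi\ii}\int e^\zeta\zeta^{-2}\dd\zeta=1$. The coefficients are real because the expanded functions are. The values of $\beta_1$ and $\beta_2$ are computed in Appendix~\ref{a:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:D}]
Let $y(\ell)=1/g(e^{-\ell})$, so that $y\sim\frac32\ell$ and $(\hD(e^{-\ell})/C_\eff)^{3/2}=\frac23y$. By Proposition~\ref{p:flow},
\[
y'=\tfrac32\big(1+\beta_2y^{-1}+\beta_3y^{-2}+\cdots\big)
\]
in the sense of asymptotic series. Define universal numbers $b_k$ by the formal identity $(1+\beta_2s+\beta_3s^2+\cdots)^{-1}=1-\beta_2s-\sum_{k\ge1}kb_ks^{k+1}$. Then
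\[
\frac{\dd}{\dd\ell}\Big(y-\beta_2\log y+\sum_{k=1}^Kb_ky^{-k}\Big)=\frac32+O(\ell^{-K-2}).
\]
The error is integrable. Hence there is a constant $\ell_0=\ell_0(\lambda,\rho)$, independent of $K$, such that
\[
y=\tfrac32s+\beta_2\log y-\sum_{k=1}^Kb_ky^{-k}+O(s^{-K-1}),\qquad s=\ell-\ell_0 .
\]
We substitute this relation into itself repeatedly. Each substitution gains a factor $1/s$ in the error, and after finitely many steps
\begin{equation}\label{e:y}
\tfrac23y=s+\tfrac23\beta_2\log s+c_0+\sum_{k=1}^Ks^{-k}\widetilde{\mathcal P}_k(\log s)+O\big((s^{-1}\log s)^{K+1}\big).
\end{equation}
The constant $c_0$ and the polynomials $\widetilde{\mathcal P}_k$ are universal, and $\deg\widetilde{\mathcal P}_k\le k$.

For $t=e^\ell$, the second expansion in Proposition~\ref{p:flow} gives
\[
\big(D_{1,1}(t)/C_\eff\big)^{3/2}=\tfrac23y\,\big(1+\gamma_1y^{-1}+\gamma_2y^{-2}+\cdots\big)^{3/2}.
\]
This again has an expansion of the form~\eqref{e:y}, with $c_0+\gamma_1$ in place of $c_0$ and different universal polynomials. Set $L=s+c_0+\gamma_1$, that is, $\log t_0=\ell_0-c_0-\gamma_1$. Re-expanding in $L$ gives~\eqref{e:main}, with $c_\star=\frac23\beta_2=\frac13+\log\frac43$.
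\end{proof}

\appendix
\section{The first two coefficients of the flow}\label{a:two}

We evaluate~\eqref{e:beta} for $k=1,2$. By~\eqref{e:rec},
\[
\delta_k(h,\zeta)=\big\langle\chi_3\sA\psi_h,\big(G^{[k-1]}_{2,4}(\zeta)-G^{[k-1]}_{2,4}(1)\big)\chi_3\sA\psi_h\big\rangle .
\]
For fixed $h$ and $k\le2$, this expression is built from averages, against the probability density $X|\psi_h|^2$, of explicit integrals over bounded domains. These integrals and their $\zeta$-derivatives are continuous in the total momentum. The numbers $\beta_k$ do not depend on the choice of $\psi_h$, being the coefficients of an expansion of $-\delta'(1)$. We may thus take $\psi_h$ so concentrated near the origin that setting the total momentum to zero changes $\partial_\zeta\delta_k(h,1)$ by at most $1/h$.

At zero total momentum, a two-particle state is an even function $\psi(p)$ of the pair $(p,-p)$, with $E=|p|^2$ and $X=\bar p^{\,2}$. By~\eqref{e:A}, $\sA\psi_h$ is replaced by the constant $\pi^{-1/2}$, up to a phase. With $R=e^{3h}$, we get
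\[
\delta_1(h,\zeta)=\frac1\pi\int_{|p|^2\le R}\Big(\frac1{\zeta+|p|^2}-\frac1{1+|p|^2}\Big)\dd p=\log\frac{\zeta+R}{1+R}-\log\zeta ,
\]
so $\beta_1=1$.

For $\beta_2$ we need $\Sigma^{[1]}_{2,4}$ on $\{|p|^2\le R\}$, for $|\zeta-1|\le\frac14$. On $\{p_1+p_2+p_3=0\}$, formula~\eqref{e:A} reads $\sA\psi=\ii(3\pi)^{-1/2}\sum_{i=1}^3\bar p_i\psi(p_i)$. Thus $\sB^{[0]}_{2,4}$ consists of three equal diagonal terms and six equal off-diagonal terms. In the diagonal terms, write the three momenta as $p$ and $-\frac p2\pm q$, so that $E=\frac34|p|^2+|q|^2$. With $\zeta_4=e^{5h}$, they give the multiplier
\[
\bar p^{\,2}\Big(\log\frac{\zeta+e^{6h}}{\zeta+\frac34|p|^2}-\log\frac{\zeta_4+e^{6h}}{\zeta_4+\frac34|p|^2}\Big).
\]
The term subtracted in~\eqref{e:rec} is the same expression with $\zeta=1$ and $p=0$ inside the bracket. Hence $\Sigma^{[1]}_{2,4}(\zeta)$ is the sum of the multiplier and of the integral operator with kernel given respectively by
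\[
\bar p^{\,2}\Big(-\log\big(\zeta+\tfrac34|p|^2\big)+O(e^{-2h})\Big),\qquad
\frac{2\bar p\bar q}\pi\Big(\frac1{\zeta+|p|^2+|q|^2+p\cdot q}+O(e^{-5h})\Big).
\]
The error terms contribute $O(he^{-2h})$ to $\delta_2$, and also to its derivative at $1$ by Cauchy's estimate. Since $G^{[1]}=-G^{[0]}\Sigma^{[1]}G^{[0]}$, we obtain
\[
\beta_2=\lim_{R\to\infty}\Big(-\partial_\zeta I_1(1,R)+\frac2{\pi^2}\,\partial_\zeta I_2(1,R)\Big),
\]
where
\begin{align*}
I_1(\zeta,R)&=\frac12\int_0^R\frac{s\log(\zeta+\frac34s)}{(\zeta+s)^2}\,\dd s,\\
I_2(\zeta,R)&=\iint_{|p|^2,|q|^2\le R}\frac{\bar p\,\bar q\;\dd p\,\dd q}{(\zeta+|p|^2)(\zeta+|q|^2)(\zeta+|p|^2+|q|^2+p\cdot q)} .
\end{align*}

For the first term, an integration by parts gives
\begin{align*}
-\lim_{R\to\infty}\partial_\zeta I_1(1,R)&=\int_0^\infty\frac{s\log(1+\frac34s)}{(1+s)^3}\,\dd s-\frac12\int_0^\infty\frac{s\,\dd s}{(1+s)^2(1+\frac34s)}\\
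&=\frac18\int_0^\infty\frac{(3+2s)\,\dd s}{(1+s)^2(1+\frac34s)}=\frac12-\frac12\log\frac43 .
\end{align*}

For the second, scaling gives $I_2(\zeta,R)=I_2(1,R/\zeta)$ for real $\zeta$, so $\partial_\zeta I_2(1,R)=-R\,\partial_RI_2(1,R)$. By rotation invariance we may replace $\bar p\bar q$ with $\frac12p\cdot q$. The two boundary terms $|p|^2=R$ and $|q|^2=R$ are equal. Writing $r=|q|/|p|$ in the first, and $\varphi$ for the angle between $p$ and $q$, we get by dominated convergence
\[
\lim_{R\to\infty}R\,\partial_RI_2(1,R)=\pi\int_0^1\!\int_0^{2\pi}\frac{\cos\varphi\,\dd\varphi\,\dd r}{1+r^2+r\cos\varphi}.
\]
Integrating in $\varphi$ and setting $r=e^{-v}$, this equals
\[
2\pi^2\int_0^\infty\Big(1-\frac{2\cosh v}{\sqrt{4\sinh^2v+3}}\Big)\dd v
=2\pi^2\lim_{v\to\infty}\Big(v-\operatorname{arsinh}\frac{2\sinh v}{\sqrt3}\Big)=-\pi^2\log\frac43 .
\]
Altogether,
\[
\beta_2=\frac12-\frac12\log\frac43+2\log\frac43=\frac12+\frac32\log\frac43 .
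\]

\end{document}
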